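\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\al}{\alpha}
\newcommand{\eps}{\varepsilon}
\newcommand{\fS}{\mathfrak S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}

\begin{document}

\title[Exceptional shifts]{The exceptional shifts in the inhomogeneous
Duffin--Schaeffer problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\psi:\N\to[0,\infty)$ be an arbitrary error function. We prove that
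for all shifts $y$ outside a set of Hausdorff dimension zero, the inequality
\[
|q\al-a-y|<\psi(q)
\]
obeys Khintchine's law without monotonicity and, for coprime $a$ and $q$,
the Duffin--Schaeffer law. In both cases we count the solutions with an
almost square-root error. The exceptional set has to depend on $\psi$: we
show that the inhomogeneous Duffin--Schaeffer conjecture is false for every
fixed $y\neq0$. For irrational $y$ it stays false if the reduced numerators
are replaced by any other choice of at least $\phi(q)$ classes modulo $q$.
\end{abstract}

\subjclass[2020]{Primary 11J83; Secondary 11K60, 28A78}
\keywords{Inhomogeneous Diophantine approximation, Duffin--Schaeffer
conjecture, Hausdorff dimension}

\maketitle

\section{Introduction}

Let $\psi:\N\to[0,\infty)$ be a function, and write $\|x\|$ for the distance
from $x$ to $\Z$. The points which the orbit of a real number $\al$
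approximates with error $\psi$ form the set
\[
E_\psi(\al):=\{y\in\R:\|q\al-y\|<\psi(q)\text{ for infinitely many }q\}.
\]
For decreasing $\psi$ this set is now well understood. In 2003, Bugeaud
\cite{Bu} and Schmeling and Troubetzkoy \cite{ST} found its Hausdorff
dimension when $\psi$ is a power function. Liao and Rams \cite{LR} gave sharp
bounds for all decreasing $\psi$, and Kim, Rams and Wang \cite{KRW} obtained
an exact formula. The Lebesgue measure was determined by Fuchs and Kim
\cite{FK}. For matrices, see the recent work of Kim and Neckrasov \cite{KN}.

We are interested in error functions with no regularity at all. The basic
question is then which shifts $y$ belong to $E_\psi(\al)$ for almost every
$\al$. Let $W(\psi,y)$ be the set of $\al\in[0,1]$ for which
\begin{equation}\label{ineq}
|q\al-a-y|<\psi(q)
\end{equation}
has infinitely many solutions $(a,q)\in\Z\times\N$, and let $\cN(Q;\al,y)$ be
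the number of solutions with $q\leq Q$. Define $W^*(\psi,y)$ and
$\cN^*(Q;\al,y)$ in the same way, with the extra condition $\gcd(a,q)=1$. The
mean values of the two counting functions over $\al\in[0,1]$ are
\[
\Psi(Q):=2\sum_{q\leq Q}\psi(q),\qquad
\Psi^*(Q):=2\sum_{q\leq Q}\frac{\phi(q)}q\psi(q),
\]
where $\phi$ is Euler's function. By the Borel--Cantelli lemma, $W(\psi,y)$ is
Lebesgue null if $\Psi$ is bounded, and $W^*(\psi,y)$ is null if $\Psi^*$ is
bounded.

Suppose that $\Psi(Q)\to\infty$. If $\psi$ decreases, then $W(\psi,y)$ has
full measure for every $y$. This extension of Khintchine's theorem was proved
by Sz\"usz \cite{Sz} in 1958 and made quantitative by Schmidt \cite{Sch} in
1964. For arbitrary $\psi$, Cassels \cite[Chapter VII]{Ca} showed that the
conclusion holds for Lebesgue almost every $y$. It can fail for $y=0$, by an
example of Duffin and Schaeffer \cite{DS}, and on any prescribed countable set
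of shifts, by Ram\'irez \cite{Ra}. Yu \cite{Yu} proved it for all
non-Liouville irrational $y$ when $\psi(q)=O(q^{-1}(\log\log q)^{-2})$.

In 1941, Duffin and Schaeffer conjectured that $W^*(\psi,0)$ has full measure
whenever $\Psi^*(Q)\to\infty$. Koukoulopoulos and Maynard \cite{KM} proved
this in 2020, and with Yang \cite{KMY} they later counted the solutions with
error $O(\Psi^*(Q)^{1/2+\eps})$. The \emph{inhomogeneous Duffin--Schaeffer
conjecture} for a shift $y$ is the same assertion about $W^*(\psi,y)$; see
\cite{Ra,HR}. Its weak form asks only that $W(\psi,y)$ have full measure when
$\Psi^*(Q)\to\infty$. The weak form was proved for rational $y$ by
Beresnevich, Hauke and Velani \cite{BHV}, and a proof for all $y$ is given in
a recent preprint of OpenAI \cite{OA}. The conjecture itself was disproved in
2026, in two independent papers.

\begin{thm}[Hauke-Treuer, Maynard and Pollington \cite{HMP}; He and Liao
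\cite{HL}]\label{known}
The inhomogeneous Duffin--Schaeffer conjecture fails for every non-zero
rational shift. It also fails for certain Liouville shifts \cite{HMP}, and for
a residual set of shifts \cite{HL}.
\end{thm}

Two questions remain. For a given $\psi$, how large is the set of shifts at
which the expected conclusion fails? And is there any shift $y\neq0$, for
instance $\sqrt2$ or a Lebesgue typical number, at which it holds for all
$\psi$? We answer both. Our main result is the following.

\begin{thm}\label{th-main}
For every function $\psi:\N\to[0,\infty)$ there is a Borel set
$Z_\psi\subset\R$ with
\[
\dim_H Z_\psi=0
\]
such that the following statements hold for every $y\notin Z_\psi$, almost
every $\al$ and every $\eps>0$.
\begin{itemize}
\item[(i)] If $\Psi(Q)\to\infty$, then
$\cN(Q;\al,y)=\Psi(Q)+O\big(\Psi(Q)^{1/2+\eps}\big)$.
\item[(ii)] If $\Psi^*(Q)\to\infty$, then
$\cN^*(Q;\al,y)=\Psi^*(Q)+O\big(\Psi^*(Q)^{1/2+\eps}\big)$.
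\end{itemize}
In particular, for $y\notin Z_\psi$, the set $W(\psi,y)$ has full measure if
$\sum\psi(q)=\infty$, and $W^*(\psi,y)$ has full measure if
$\sum\phi(q)\psi(q)/q=\infty$.
\end{thm}

Thus the null set in Cassels' theorem has dimension zero, and the same is true
for reduced fractions. The proof does not use the main theorems of \cite{KM}
or \cite{OA}. For the sets $E_\psi(\al)$ we get a zero-one law on every
fractal.

\begin{cor}\label{cor-E}
Let $\nu$ be a Borel probability measure on $\R$ which vanishes on Borel sets
of Hausdorff dimension zero. Then, for almost every $\al$, the measure
$\nu(E_\psi(\al))$ is $0$ if $\sum\psi(q)$ converges and $1$ if it diverges.
If the series diverges and $F$ is a Borel set of positive dimension, then
$\dim_H(E_\psi(\al)\cap F)=\dim_HF$ for almost every $\al$.
\end{cor}

\begin{exa}
Let $(q_n)$ be any increasing sequence of positive integers. Put
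$\psi(q_n)=1/n$, and $\psi=0$ elsewhere. By Theorem \ref{th-main}, for almost
every $y$ with respect to the natural measure on the middle third Cantor set,
and for almost every $\al$,
\[
\#\{n\leq N:\|q_n\al-y\|<1/n\}=2\log N+O\big((\log N)^{1/2+\eps}\big).
\]
\end{exa}

The answer to the second question is negative. Hence $Z_\psi$ cannot be
avoided by imposing a Diophantine condition on an irrational shift.

\begin{thm}\label{th-every}
Let $\Gamma$ be a countable set of non-zero real numbers. There is a function
$\psi:\N\to[0,1/2]$ such that
\[
\sum_{q=1}^\infty\Big(\frac{\phi(q)}q\Big)^{\kappa}\psi(q)=\infty
\quad\text{for all }\kappa<2,
\]
while $W^*(\psi,y)$ is null for every $y\in\Gamma$.
\end{thm}

Together with \cite{KM}, this shows that \emph{the Duffin--Schaeffer
conjecture holds for the shift $y$ if and only if $y=0$}.

One might hope to rescue the conjecture by adapting the notion of a reduced
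fraction to the shift, as is done in \cite{Sch,CT,BHV}. For irrational shifts
this is impossible. Call $S=(S_q)_{q\geq1}$ a \emph{system of numerators} if
each $S_q$ is a set of at least $\phi(q)$ residue classes modulo $q$. Let
$W_S(\psi,y)$ be the set of $\al\in[0,1]$ for which \eqref{ineq} has
infinitely many solutions with $a\bmod q\in S_q$.

\begin{thm}\label{th-system}
Let $y$ be irrational and let $S$ be any system of numerators. There is a
function $\psi:\N\to[0,1/2]$ such that
\[
\sum_{q=1}^\infty\frac{\#S_q}q\Big(\frac{\phi(q)}q\Big)^{\kappa}\psi(q)=\infty
\quad\text{for all }\kappa<1,
\]
while $W_S(\psi,y)$ is null.
\end{thm}

Taking all residues, we see that the exponent of $\phi(q)/q$ in the weak
conjecture cannot be lowered for any irrational shift.

For $y=A/B$ in lowest terms, let $S_q$ consist of the $a$ with
$\gcd(aB+A,q)=1$. Then $\phi(q)\leq\#S_q\leq B\phi(q)$, and by
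\cite[Theorem 14]{BHV} the set $W_S(\psi,y)$ has full measure whenever
$\Psi^*(Q)\to\infty$. Combining this with Theorem \ref{th-system} for
$\kappa=0$, we obtain a complete classification.

\begin{cor}
A real number $y$ is rational if and only if there is a system of numerators
$S$ such that $W_S(\psi,y)$ has full measure for every $\psi$ with
$\sum\#S_q\,\psi(q)/q=\infty$.
\end{cor}

We do not know whether divergence at the endpoint $\kappa=2$ in Theorem
\ref{th-every} forces $W^*(\psi,y)$ to have full measure for every $y$.

Throughout the paper, $p$ and $\ell$ denote primes, $(a,b)$ is also used for
the greatest common divisor, $|A|$ is the Lebesgue measure of a set $A$, and
$e(x)=e^{2\pi ix}$. We use freely that $n/\phi(n)$ and the number of divisors
of $n$ are $O_\eps(n^\eps)$.

\section{Variance on average over the shift}

This section leads to Proposition \ref{variance}, from which Theorem
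\ref{th-main} follows quickly. Averaging over the shift improves the
correlation of two denominators $q,r$ by a power of the height of $q/r$, but
only for most values of this ratio. We therefore need to know that the pairs
from an arbitrary set of integers cannot concentrate on a few ratios of small
height. This is the content of the first lemma.

\begin{lem}\label{ratios}
Let $1/2<u<1$ and $\eps>0$. For every finitely supported sequence of
non-negative numbers $(x_q)$,
\[
\sum_{(m,n)=1}(mn)^{-\eps}\Big(\sum_{g\geq1}(x_{gm}x_{gn})^u\Big)^{1/u}
\ll_{u,\eps}\Big(\sum_qx_q\Big)^2.
\]
\end{lem}

The proof works one prime at a time. It is modelled on the tensor kernel lemma
of \cite[Section 2]{OA}, which in turn adapts a concentration argument of
Green and Walker \cite{GW}. That lemma treats the kernels $(mn)^{-s}$. By
bounding a norm in the ratio $m/n$, we are able to treat kernels with no
multiplicative structure.

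\begin{proof}
For a weight $w\geq0$ on $\Z^k$, let $C(w)$ be the least constant such that
\begin{equation}\label{tensor}
\sum_jw(j)\Big(\sum_i(x_{i+j}x'_i)^u\Big)^{1/u}
\leq C(w)\sum_ix_i\sum_ix'_i
\end{equation}
for all finitely supported $x,x':\Z^k\to[0,\infty)$.

We claim that $C(w_1\otimes w_2)\leq C(w_1)C(w_2)$. Write $i=(i_1,i_2)$ and
$j=(j_1,j_2)$, and let $X_{i_1},X'_{i_1}$ be the sums of $x_i,x'_i$ over
$i_2$. For fixed $j_1$, Minkowski's inequality gives
\[
\Big(\sum_{j_2}w_2(j_2)\Big(\sum_{i_1}\sum_{i_2}(x_{i+j}x'_i)^u\Big)^{1/u}
\Big)^{u}\leq\sum_{i_1}\big(C(w_2)X_{i_1+j_1}X'_{i_1}\big)^u.
\]
The claim follows on raising this to the power $1/u$, multiplying by
$w_1(j_1)$ and summing over $j_1$.

Now take $k=1$ and $w_p(j)=p^{-\eps|j|}$. Suppose that
$\sum x_i=\sum x'_i=1$, and put $h_j=\sum_i(x_{i+j}x'_i)^u$. Since $2u>1$,
any two non-negative sequences satisfy
\begin{equation}\label{cs}
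\sum_i(a_ib_i)^u\leq\Big(\sum_i\sqrt{a_ib_i}\Big)^{2u}
\leq\Big(\sum_ia_i\sum_ib_i\Big)^u.
\end{equation}
So $h_j\leq1$, and $C(w_p)$ is finite. Let $i_0$ maximize $x_ix'_i$, and
write $x_{i_0}x'_{i_0}=1-\xi$. Then
\[
h_0^{1/u}\leq h_0\leq(1-\xi)^{u-1/2}\sum_i\sqrt{x_ix'_i}
\leq1-(u-\tfrac12)\xi.
\]
Both $x$ and $x'$ have mass at most $\xi$ outside $i_0$. For $j\neq0$, the
term $i=i_0$ of $h_j$ is thus at most $\xi^u$, and by \eqref{cs} so is the sum
of the other terms. Hence $h_j^{1/u}\leq4\xi$, and
\[
\sum_jw_p(j)h_j^{1/u}\leq1-(u-\tfrac12)\xi+\frac{8\xi}{p^\eps-1}.
\]
It follows that $C(w_p)\leq1$ for all large $p$. The lemma is \eqref{tensor}
for the product of the weights $w_p$ over the primes which occur, once each
integer is identified with its vector of exponents.
\end{proof}

We treat the two counting problems together. Let $f_q(\al,y)$ be the number of
integers $a$ satisfying \eqref{ineq}, where either all $a$ are allowed (the
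\emph{unrestricted case}) or only those coprime to $q$ (the \emph{reduced
case}). Put
\[
\lambda_q:=\int_0^1f_q\,d\al,\qquad
C_{q,r}(y):=\int_0^1f_qf_r\,d\al-\lambda_q\lambda_r.
\]
Then $\lambda_q$ equals $2\psi(q)$ or $2\psi(q)\phi(q)/q$, respectively.
Denominators with $\psi(q)=0$ play no role and are discarded.

Given $q$ and $r$, we write
\[
q=gm,\quad r=gn,\quad(m,n)=1,\qquad H=mn,\quad z=n-m,
\]
\[
t_1=n\psi(q),\qquad t_2=m\psi(r),\qquad t=\max(t_1,t_2).
\]
Let $\tau$ be the convolution of the uniform probability densities on
$[-t_1,t_1]$ and $[-t_2,t_2]$. For $d\in\N$, put
\begin{equation}\label{poisson}
D_d(y):=\sum_{c\in d\Z}\tau(c+zy)-\frac1d
=\frac1d\sum_{k\neq0}\widehat\tau(k/d)\,e(kzy/d).
\end{equation}
The second equality is Poisson's formula. The function $\tau$ is unimodal with
maximum $1/(2t)$. By Euler's summation formula, $|D_d|$ is at most half the
total variation of $\tau$, that is,
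\begin{equation}\label{trivial}
|D_d(y)|\leq\frac1{2t}.
\end{equation}

The next lemma is the classical overlap computation (compare \cite{PV} and
\cite{HR}).

\begin{lem}\label{overlap}
We have
\[
\int_0^1f_qf_r\,d\al=\lambda_q\lambda_r\sum_{c\in\Z}\fS(c)\tau(c+zy).
\]
In the unrestricted case $\fS=1$. In the reduced case
\[
\fS(c)=\frac H{\phi(H)}\mathbf 1_{(c,H)=1}\sum_{h\mid c}\rho_h,
\]
where the $\rho_h$ are supported on the divisors of $g$ coprime to $H$, and
satisfy $0\leq\rho_h\leq h/\phi(h)^2$ and $\sum\rho_h/h=1$. In both cases
$C_{q,q}(y)\leq\lambda_q$.
\end{lem}

\begin{proof}
Let $L=gmn$. The intervals of $\al$ defined by \eqref{ineq} for $(a,q)$ and
$(b,r)$ meet in a set of length $4t_1t_2L^{-1}\tau(na-mb+zy)$. Summing over
the allowed $a$ in one period and all allowed $b\in\Z$, we get the stated
formula, where $\fS(c)/L$ is the probability that
\[
\frac aq-\frac br\equiv\frac cL\pmod1
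\]
for independent, uniformly chosen allowed residues $a\bmod q$ and $b\bmod r$.
In the unrestricted case this probability is $1/L$.

In the reduced case, the components of $a/q-b/r$ at different primes are
independent. If $p\mid H$, then $p$ divides $q$ and $r$ to different powers,
and the $p$-component is uniform among the elements of maximal order. This
contributes the factor $\frac p{p-1}\mathbf 1_{p\nmid c}$ to $\fS(c)$. If
$p\mid g$ and $p\nmid H$, the $p$-component is the difference of two
independent uniform units, and the factor is
\[
1-\frac1{(p-1)^2}+\frac p{(p-1)^2}\mathbf 1_{p\mid c}.
\]
Expanding the product of the latter factors gives the numbers $\rho_h$.

If $q=r$, then $H=1$ and $t=\psi(q)$. Setting $\rho_h=\mathbf 1_{h=1}$ in the
unrestricted case, we have in both cases, by \eqref{trivial},
\[
C_{q,q}=\lambda_q^2\sum_h\rho_hD_h
\leq\frac{\lambda_q^2\,\fS(0)}{2\psi(q)}=\lambda_q.\qedhere
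\]
\end{proof}

The common factor $g$ may be arbitrarily large. The following majorant has
bounds which do not involve it.

\begin{lem}\label{sieve}
Let $q\neq r$, $X\geq H$, $1\leq Y\leq X$ and $\eps>0$. There are real numbers
$w_d$, vanishing for $d>Y^3$, such that $\fS(c)\leq\sum_{d\mid c}w_d$ for all
integers $|c|\leq X$, and
\[
\sum_d|w_d|\ll_\eps X^\eps,\qquad
\sum_d\frac{w_d}d\leq1+O_\eps\Big(\frac{X^\eps}Y\Big).
\]
\end{lem}

\begin{proof}
In the unrestricted case take $w_d=\mathbf 1_{d=1}$. In the reduced case put
\[
U_1(c)=\frac H{\phi(H)}\Big(\sum_{k\mid(c,H),\ k\leq Y}\mu(k)\Big)^2,\qquad
U_2(c)=\sum_{h\mid c,\ h\leq Y}\rho_h+\frac{C_\eps X^{\eps/2}}Y,
\]
where $\mu$ is the M\"obius function. Clearly
$U_1(c)\geq\frac H{\phi(H)}\mathbf 1_{(c,H)=1}$. If $C_\eps$ is large enough,
the divisor bound gives $U_2(c)\geq\sum_{h\mid c}\rho_h$ for $0<|c|\leq X$.
Moreover $\fS(0)=0$, because $H>1$. So $\fS(c)\leq U_1(c)U_2(c)$ for all
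$|c|\leq X$. Expanding, we can write $U_1(c)U_2(c)=\sum_{d\mid c}w_d$ with
$d\leq Y^3$ and $\sum|w_d|\ll X^\eps$.

The sum $\sum w_d/d$ is the mean value of $U_1U_2$. The two factors have
coprime periods, so it is the product of their mean values. The mean value of
$U_2$ is at most $1+C_\eps X^{\eps/2}/Y$. That of $U_1$ is
\[
\frac H{\phi(H)}\sum_{k,k'\mid H,\ k,k'\leq Y}
\frac{\mu(k)\mu(k')}{\operatorname{lcm}(k,k')}.
\]
Without the restriction $k,k'\leq Y$ the double sum would equal $\phi(H)/H$,
and each omitted term has modulus at most $1/Y$. Hence the mean value of $U_1$
is $1+O(X^{\eps/2}/Y)$.
\end{proof}

For the rest of the section, $\nu$ is a compactly supported probability
measure on $\R$ such that, for some $0<s\leq1$,
\begin{equation}\label{frostman}
\nu(I)\ll|I|^s\quad\text{for all intervals }I.
\end{equation}
We fix $0<\eta\leq s/16$ and put
\[
u=\frac12+\eta,\qquad v=\frac1{1-u}\in(2,3),\qquad\delta=\frac s{96}.
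\]
Implied constants may depend on $\nu$, $s$ and $\eta$, but not on $\psi$. For
positive integers $M$ and $z$ define
\[
G_M(z):=\sum_{d\leq(2M)^{6\delta}}\ \sum_{k\geq1}k^{2\eta-1}
|\widehat\nu(kz/d)|.
\]

\begin{lem}\label{fourier}
We have
$\displaystyle\Big(\frac1M\sum_{z\leq2M}G_M(z)^v\Big)^{1/v}\ll M^{-s/8}$.
\end{lem}

\begin{proof}
Let $d,J\in\N$. For any $y'$ and $\theta>0$, the part of the support of $\nu$
on which $\|(y-y')/d\|\leq\theta$ is covered by $O(1)$ intervals of length
$2d\theta$. Its measure is therefore $O((d\theta)^s)$. Using the Fej\'er
kernel of order $2J$ and dyadic values of $\theta$, we get
\[
\sum_{j\leq J}|\widehat\nu(j/d)|^2
\ll\iint\frac{J\,d\nu(y)\,d\nu(y')}{(1+J\|(y-y')/d\|)^2}
\ll J\Big(\frac dJ\Big)^s.
\]
For $K$ a power of $2$, put
$\beta_{K,d}(z)=K^{-1}\sum_{K\leq k<2K}|\widehat\nu(kz/d)|$. This is at most
$1$, so $\beta_{K,d}^v\leq\beta_{K,d}^2$. An integer $j\leq4KM$ has
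$O((KM)^{s/4})$ representations as $kz$. By the Cauchy--Schwarz inequality,
\[
\frac1M\sum_{z\leq2M}\beta_{K,d}(z)^v
\ll\frac{(KM)^{s/4}}{KM}\sum_{j\leq4KM}|\widehat\nu(j/d)|^2
\ll d^s(KM)^{-3s/4}.
\]
Since $v<3$, Minkowski's inequality bounds the quantity in the lemma by a
constant times
\[
\sum_{d\leq(2M)^{6\delta}}\sum_KK^{2\eta}\,d\,(KM)^{-s/4}
\ll M^{12\delta-s/4}=M^{-s/8}.\qedhere
\]
\end{proof}

\begin{prop}\label{variance}
Let $\cB\subset\N$ be finite and put
$\lambda(\cB)=\sum_{q\in\cB}\lambda_q$. In both the unrestricted and the
reduced case,
\[
\int\!\!\int_0^1\Big(\sum_{q\in\cB}\big(f_q(\al,y)-\lambda_q\big)\Big)^2
d\al\,d\nu(y)\ll\lambda(\cB)+\lambda(\cB)^{2u}.
\]
\end{prop}

\begin{proof}
The left hand side is $\sum_{q,r\in\cB}\int C_{q,r}\,d\nu$. By Lemma
\ref{overlap}, the terms with $q=r$ contribute at most $\lambda(\cB)$. For the
other terms we only need upper bounds. Put $\eps=\delta\eta/2$.

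\smallskip
\noindent{\it One pair of denominators}.
Let $q\neq r$, and let $M$ be the power of $2$ with $M\leq\max(m,n)<2M$. If $y$
lies in the support of $\nu$ and $\tau(c+zy)\neq0$, then $|c|\leq X$, where
$X:=C_\nu(H+t)$ for a suitable constant $C_\nu\geq2$. Lemmas \ref{overlap} and
\ref{sieve}, with $Y=\max(t,H^\delta)$, give
\begin{equation}\label{onepair}
\frac1{\lambda_q\lambda_r}\int C_{q,r}\,d\nu
\leq\sum_{d\leq Y^3}|w_d|\,\Big|\int D_d\,d\nu\Big|
+O\Big(\frac{X^\eps}Y\Big).
\end{equation}
Note that $(t_1t_2)^{u-1}\geq t^{2\eta-1}$.

{\bf Case 1}: $t\geq H^\delta$. Then $Y=t$ and $X^\eps\ll t^{\eta/2}$. By
\eqref{trivial}, the right hand side of \eqref{onepair} is
\[
\ll t^{\eta/2-1}=t^{2\eta-1}t^{-3\eta/2}\leq(t_1t_2)^{u-1}H^{-3\eps}.
\]

{\bf Case 2}: $t<H^\delta$. Then $X\ll H$ and
$(t_1t_2)^{u-1}\geq H^{4\eps-\delta}$, so the error term in \eqref{onepair} is
again $O((t_1t_2)^{u-1}H^{-3\eps})$. For the sum over $d$ we use
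\eqref{poisson} and the bound
\[
|\widehat\tau(\xi)|\leq
\min\Big(1,\frac1{t_1|\xi|}\Big)\min\Big(1,\frac1{t_2|\xi|}\Big)
\leq(t_1t_2)^{u-1}|\xi|^{2\eta-1}.
\]
They yield
\[
\Big|\int D_d\,d\nu\Big|\leq2(t_1t_2)^{u-1}\sum_{k\geq1}k^{2\eta-1}
|\widehat\nu(k|z|/d)|.
\]
As $Y^3=H^{3\delta}\leq(2M)^{6\delta}$, the sum over $d$ is
$O((t_1t_2)^{u-1}H^\eps G_M(|z|))$.

We have $t_1t_2=H\psi(q)\psi(r)\geq H\lambda_q\lambda_r/4$. So in both cases,
for some constant $C$,
\begin{equation}\label{kernel}
\int C_{q,r}\,d\nu\leq C(\lambda_q\lambda_r)^uH^{u-1}
\big(H^{-3\eps}+H^\eps G_M(|n-m|)\big).
\end{equation}
Apart from the factor $(\lambda_q\lambda_r)^u$, this bound depends only on
$m$ and $n$.

\smallskip
\noindent{\it Summation}.
Put $x_q=\lambda_q\mathbf 1_\cB(q)$ and $R(m,n)=\sum_g(x_{gm}x_{gn})^u$. By
H\"older's inequality, the sum of the right hand sides of \eqref{kernel} over
$q\neq r$ in $\cB$ is at most
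\[
C\Big(\sum_{m,n}\big(H^{-\eps}R(m,n)\big)^{1/u}\Big)^u
\Big(\sum_{m,n}\frac{\big(H^{-2\eps}+H^{2\eps}G_M(|n-m|)\big)^v}H\Big)^{1/v},
\]
where $m,n$ run over distinct coprime positive integers. By Lemma
\ref{ratios}, the first factor is $O(\lambda(\cB)^{2u})$.

It remains to see that the second sum is finite. The series
$\sum(mn)^{-1-2\eps v}$ converges. In the part involving $G_M$ we may assume by
symmetry that $m<n$, so that $M\leq n<2M$. By Lemma \ref{fourier}, this part is
\[
\ll\sum_MM^{12\eps}\sum_{m<2M}\frac1m\cdot\frac1M\sum_{z\leq2M}G_M(z)^v
\ll\sum_MM^{12\eps-s/4}\log(2M).
\]
Here $M$ runs over the powers of $2$ and $12\eps<s/8$, so the series
converges.
\end{proof}

\section{Proof of Theorem \ref{th-main}}

We prove (i). The proof of (ii) is obtained by adding stars, and $Z_\psi$ is
then the union of the two exceptional sets. Suppose that $\Psi(Q)\to\infty$,
and write
\[
\Delta(Q)=\cN(Q;\al,y)-\Psi(Q)=\sum_{q\leq Q}(f_q-\lambda_q).
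\]
The pairs $(\al,y)$ for which $\Delta(Q)=O(\Psi(Q)^{1/2+\eps})$ for every
$\eps>0$ form a Borel set. Hence the set $Z$ of those $y$ for which this
property fails on a set of $\al\in[0,1]$ of positive measure is Borel too.

Assume that $\dim_HZ>0$. By Frostman's lemma \cite[Theorem 8.8]{Ma}, some
compact subset of $Z$ carries a probability measure $\nu$ satisfying
\eqref{frostman}. Fix $0<\eta\leq s/16$ and let $u=1/2+\eta$. We pass from
Proposition \ref{variance} to a pointwise bound by the dyadic method of
Rademacher and Menshov.

Call $Q$ \emph{marked} if it is the smallest or the largest positive integer
with its value of $\lfloor\Psi(Q)\rfloor$. For $J\geq1$, let $Q_1<\dots<Q_T$ be
the marked integers with $\Psi(Q)<2^J$, and put $Q_0=0$. Then $T\leq2^{J+1}$.
Each interval $(0,Q_i]$ is a disjoint union of at most $J+2$ blocks of the form
$(Q_{k2^j},Q_{(k+1)2^j}]$ with $0\leq j\leq J+1$. For fixed $j$ these blocks
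are disjoint, so their masses $\lambda(\cB)$ add up to less than $2^J$. By the
Cauchy--Schwarz inequality and Proposition \ref{variance},
\[
\int\!\!\int_0^1\max_{i\leq T}\Delta(Q_i)^2\,d\al\,d\nu\ll J^22^{2uJ}.
\]
By Markov's inequality and the Borel--Cantelli lemma, for almost every
$(\al,y)$ with respect to $d\al\,d\nu$ we have
$\max_{i\leq T}|\Delta(Q_i)|\leq J^22^{uJ}$ for all large $J$.

Every $Q$ lies between two marked integers with the same value of
$\lfloor\Psi\rfloor$, and $\cN$ is non-decreasing in $Q$. Hence, almost
everywhere,
\[
\Delta(Q)=O\big(\Psi(Q)^{1/2+\eta}\log^2\Psi(Q)\big)\qquad(Q\to\infty).
\]
Letting $\eta$ tend to zero along a sequence and applying Fubini's theorem, we
find that $\nu(Z)=0$. This contradiction proves the theorem.\qed

\medskip
{\bf Proof of Corollary \ref{cor-E}}: For $\al\in[0,1]$, the conditions
$y\in E_\psi(\al)$ and $\al\in W(\psi,y)$ are the same. Since $\nu(Z_\psi)=0$,
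the first assertion follows from Theorem \ref{th-main}, the Borel--Cantelli
lemma and Fubini's theorem. For each rational $0<s<\dim_HF$, apply it to a
measure on $F$ satisfying \eqref{frostman}. For almost every $\al$, the set
$E_\psi(\al)\cap F$ has full measure, so its dimension is at least $s$.\qed

\section{Proof of Theorems \ref{th-every} and \ref{th-system}}

Divisors of one large integer have served as denominators in counterexamples
since \cite{DS}. Ram\'irez \cite{Ra} adapted such examples to a given shift,
and primes in Bohr sets occur in this context in the work of Hesseling and
Ram\'irez \cite{HeR}. For a single rational shift, the failure of the
conjecture is contained in Theorem \ref{known}.

Our denominators have the form $P\Pi/(d\ell)$, where $d\mid P$ and $\ell$ is a
prime factor of $\Pi$. Omitting $\ell$ replaces the shift $y$ by $\ell y$,
which we arrange to be nearly rational. This changes $\phi(q)/q$ only by a
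bounded factor. We choose $\Pi$ at random, so that $q$ gives almost no
information about the omitted prime. Then $S_q$ cannot be adapted to the new
shift.

For a system of numerators $S$, put $\sigma(q)=\#S_q/q$. Let $A_q(y)$ be the
set of $\al\in[0,1]$ which satisfy \eqref{ineq} for some $a$ with
$a\bmod q\in S_q$. All implied constants in this section are absolute.

\begin{prop}\label{block}
Let $\Gamma$ be a non-empty finite set of non-zero real numbers and let $S$ be
a system of numerators. Suppose that all elements of $\Gamma$ are irrational,
or that every $S_q$ is the set of reduced classes. For every $\Lambda\geq1$
there is $m_0>0$ with the following property. Given $Q_0$, there are a finite
set $\cB$ of integers larger than $Q_0$ and a function $\psi:\cB\to(0,1/2]$
such that
\begin{itemize}
\item[(a)] $\phi(q)/q\asymp e^{-\Lambda}$ for all $q\in\cB$;
\item[(b)] the mass $\cM:=\sum_{q\in\cB}\sigma(q)\psi(q)$ lies in $[m_0,1]$;
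\item[(c)] $\big|\bigcup_{q\in\cB}A_q(y)\big|\ll\#\Gamma\,e^{-\Lambda}\cM$ for
all $y\in\Gamma$.
\end{itemize}
\end{prop}

\begin{proof}
Let $1,\beta_1,\dots,\beta_h$ be a basis of the $\Q$-vector space spanned by
$1$ and $\Gamma$. Choose $B\in\N$ such that, for all $y\in\Gamma$,
\[
By=c_0(y)+c_1(y)\beta_1+\dots+c_h(y)\beta_h\quad\text{with }c_i(y)\in\Z.
\]

\smallskip
\noindent{\it The small primes}.
Take $k$ so large that
\[
\frac{B(\Lambda+1)}{k+1}\leq e^{-2\Lambda},\qquad
\frac{(\Lambda+1)^k}{k!}\leq\frac12.
\]
Let $P$ be a product of distinct primes, each larger than $k$, $B$ and all
$|c_i(y)|$, with $\Lambda\leq\sum_{p\mid P}1/p\leq\Lambda+1$. There are
necessarily more than $k$ of them. Let $\cD_j$ be the set of divisors of $P$
with exactly $j$ prime factors, and put $\Sigma_j=\sum_{d\in\cD_j}1/d$. Since
$(j+1)\Sigma_{j+1}\leq(\Lambda+1)\Sigma_j$, we have
\begin{equation}\label{sigma}
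0<\Sigma_k\leq\tfrac12,\qquad B\Sigma_{k+1}\leq e^{-2\Lambda}\Sigma_k.
\end{equation}
For $d\in\cD_k$ we have $\sum_{p\mid d}1/p\leq1$, and therefore
\begin{equation}\label{euler}
\prod_{p\mid P/d}\Big(1-\frac1p\Big)\asymp e^{-\Lambda}.
\end{equation}
None of these choices depends on $Q_0$.

\smallskip
\noindent{\it The large primes}.
Fix $0<\theta<1/2$ with $\theta\sum_i|c_i(y)|\leq1/P$ for all $y\in\Gamma$.
Call a prime $\ell$ \emph{admissible} if $\ell\equiv1\pmod P$ and
$\|\ell\beta_i\|<\theta$ for $1\leq i\leq h$. Let $b_i(\ell)$ be the integer
nearest to $\ell\beta_i$, and call $(b_i(\ell)\bmod P)_{1\leq i\leq h}$ the
\emph{type} of $\ell$. The integer
\[
b(\ell,y):=\ell c_0(y)+\sum_{i=1}^hc_i(y)b_i(\ell)
\]
satisfies
\begin{equation}\label{near}
|B\ell y-b(\ell,y)|\leq1/P.
\end{equation}

Vinogradov's theorem \cite[Chapter XI]{Vi} states that
$\sum_{\ell\leq x}e(\ell\beta)=o(x/\log x)$ for every irrational $\beta$.
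Detect the congruence $\ell\equiv1\pmod P$ by additive characters, and apply
Weyl's criterion and the prime number theorem for progressions. We find that
the vectors $(\ell\beta_1/P,\dots,\ell\beta_h/P)$, for primes
$\ell\equiv1\pmod P$, are equidistributed modulo $\Z^h$. So the admissible
primes of each of the $P^h$ types have positive density among all primes, and
their reciprocals have a divergent sum.

Let $L_0>\max(Q_0,P)$ be large in terms of $\Lambda$. By the above, there is a
finite set $\cU$ of admissible primes $\ell>L_0$ in which the reciprocals of
the primes of each type add up to a number in $[P^{-h},2P^{-h}]$. In
particular, $1\leq\sum_{\ell\in\cU}1/\ell\leq2$.

For $\cL\subset\cU$ let $\Pi=\Pi(\cL)$ be the product of its elements. We take
for $\cB$ the set of the distinct integers
\[
q=\frac{P\Pi}{d\ell}\quad(d\in\cD_k,\ \ell\in\cL),\qquad\text{with}\qquad
\psi(q)=\frac1{d\ell}.
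\]
For every choice of $\cL$, property (a) holds by \eqref{euler}, and
$\cM\leq2\Sigma_k\leq1$.

\smallskip
\noindent{\it Covering}.
Let $y\in\Gamma$ and suppose that \eqref{ineq} holds with $q=P\Pi/(d\ell)$.
Multiplying it by $Bd\ell$ and using \eqref{near}, we get
\[
\big|BP\Pi\al-d\big(B\ell a+b(\ell,y)\big)\big|<2B.
\]
Let $\chi(a,d,\ell,y)$ be $1$ if $B\ell a+b(\ell,y)$ is coprime to $P/d$, and
$0$ otherwise. If $\chi=0$, then $BP\Pi\al$ lies within $2B$ of a multiple of
some $d'\in\cD_{k+1}$. For a given $d'$, this happens on a subset of $[0,1]$ of
measure at most $4B/d'$. By \eqref{sigma},
\begin{equation}\label{cover}
\Big|\bigcup_{q\in\cB}A_q(y)\Big|\leq4e^{-2\Lambda}\Sigma_k+2V_y,
\end{equation}
where
\[
V_y:=\sum_{d\in\cD_k}\sum_{\ell\in\cL}\frac1{d\ell}\cdot\frac1q
\sum_{a\in S_q}\chi(a,d,\ell,y),\qquad q=\frac{P\Pi}{d\ell}.
\]

\smallskip
\noindent{\it Choice of $\cL$}.
Let $\E$ denote the average over all subsets $\cL\subset\cU$. For any function
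$F$,
\begin{equation}\label{swap}
\E\sum_{\ell\in\cL}F(\ell,\cL\setminus\{\ell\})
=\E\sum_{\ell\in\cU\setminus\cL}F(\ell,\cL).
\end{equation}
Put $T=\sum_{d\in\cD_k}\sigma(P\Pi/d)/d$. Since
$\phi(q)/q\leq\sigma(q)\leq1$, we have
$e^{-\Lambda}\Sigma_k\ll T\leq\Sigma_k$. The sum
$\sum_{\ell\in\cU\setminus\cL}1/\ell$ has mean at least $1/2$ and variance at
most $1/(2L_0)$. So it is less than $1/4$ with probability at most $8/L_0$. As
$L_0$ is large, \eqref{swap} gives
\begin{equation}\label{meanM}
\E\cM=\E\Big(T\sum_{\ell\in\cU\setminus\cL}\frac1\ell\Big)
\geq\frac14\Big(\E T-\frac{8\Sigma_k}{L_0}\Big)\geq\frac18\,\E T.
\end{equation}
Applied to $V_y$, the same identity gives
\[
\E V_y\leq\E\sum_{d\in\cD_k}\frac1d\cdot\frac1q\sum_{a\in S_q}
\sum_{\ell\in\cU}\frac{\chi(a,d,\ell,y)}\ell,\qquad q=\frac{P\Pi}d.
\]
The point is that $q$, and hence $S_q$, no longer depends on $\ell$. We claim
that
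\begin{equation}\label{claim}
\frac1q\sum_{a\in S_q}\sum_{\ell\in\cU}\frac{\chi(a,d,\ell,y)}\ell
\ll e^{-\Lambda}\sigma(q).
\end{equation}

{\bf Case 1}: $y$ is irrational. Then some $c_i(y)$ with $i\geq1$ is non-zero,
and so it is invertible modulo $P$. Recall that $\ell\equiv1\pmod P$. For fixed
$a$, the class of $B\ell a+b(\ell,y)$ modulo $P$ thus depends only on the type
of $\ell$, and each class arises from exactly $P^{h-1}$ types. Hence the sum
over $\ell$ is at most $2\prod_{p\mid P/d}(1-1/p)$, and \eqref{claim} follows
from \eqref{euler}.

{\bf Case 2}: $y$ is rational. Then $S_q$ consists of the reduced classes, and
$B\ell a+b(\ell,y)\equiv Ba+c_0(y)\pmod P$. Since $y\neq0$, both $B$ and
$c_0(y)$ are invertible modulo $P$. The proportion of reduced classes $a$ with
$\chi=1$ is therefore $\prod_{p\mid P/d}(1-1/(p-1))$. Again \eqref{claim}
follows from \eqref{euler}.

Thus $\E V_y\ll e^{-\Lambda}\E T$. Together with \eqref{meanM}, this shows that
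\[
e^{-\Lambda}\Sigma_k+\frac{e^\Lambda}{\#\Gamma}\sum_{y\in\Gamma}V_y\leq C\cM
\]
holds on average over $\cL$, with an absolute constant $C$. We fix a set $\cL$
for which it holds. Then (b) is true with $m_0=e^{-\Lambda}\Sigma_k/C$, and (c)
follows from \eqref{cover}.

Finally, $\cL$ has at least two elements, since otherwise
$\cM\leq\Sigma_k/L_0<m_0$. So every $q\in\cB$ has a prime factor larger than
$Q_0$.
\end{proof}

{\bf Proof of Theorems \ref{th-every} and \ref{th-system}}: For Theorem
\ref{th-every}, let $S$ be the system of reduced classes, and let $\Gamma_j$
consist of the first $j$ terms of a sequence which lists $\Gamma$ (we may
assume $\Gamma\neq\emptyset$). For Theorem \ref{th-system}, let
$\Gamma_j=\{y\}$.

We define $\psi$ in stages $j=1,2,\dots$. At stage $j$ we apply Proposition
\ref{block} repeatedly to $\Gamma_j$ with $\Lambda=j$, each time taking $Q_0$
larger than all the denominators used before. By (b), after finitely many
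applications we have a finite set $\mathcal Q_j$ with
\[
\frac{e^j}{j^3}\leq\sum_{q\in\mathcal Q_j}\sigma(q)\psi(q)
\leq\frac{e^j}{j^3}+1.
\]
Put $\psi=0$ outside the sets $\mathcal Q_j$. For $0\leq\kappa<1$, property (a)
gives
\[
\sum_{q\in\mathcal Q_j}\sigma(q)\Big(\frac{\phi(q)}q\Big)^\kappa\psi(q)
\gg\frac{e^{(1-\kappa)j}}{j^3}\longrightarrow\infty.
\]
This implies the divergence required in Theorem \ref{th-system}. It also
implies that required in Theorem \ref{th-every}, where $\sigma(q)=\phi(q)/q$.

On the other hand, each shift $y$ under consideration belongs to $\Gamma_j$
for all large $j$. For these $j$, property (c) gives
\[
\Big|\bigcup_{q\in\mathcal Q_j}A_q(y)\Big|
\ll je^{-j}\Big(\frac{e^j}{j^3}+1\Big)\ll\frac1{j^2}.
\]
By the Borel--Cantelli lemma, $W_S(\psi,y)$ is null.\qed

\end{document}
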